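\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathptmx,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Pbb{\mathbb{P}}
\def\Ocal{\mathcal{O}}
\def\Acal{\mathcal{A}}
\def\Jcal{\mathcal{J}}
\def\Kcal{\mathcal{K}}
\def\Lcal{\mathcal{L}}
\def\Ncal{\mathcal{N}}
\def\Qcal{\mathcal{Q}}
\def\Wcal{\mathcal{W}}
\def\Ycal{\mathcal{Y}}
\def\Zcal{\mathcal{Z}}
\newcommand\hhat{\hat{h}}
\newcommand\hH{h_{\mathrm{Hdg}}}
\newcommand\lb{\langle}
\newcommand\rb{\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Uniform sparsity of small marked points]{Uniform sparsity of small marked points for hyperbolic automorphisms of K3 surfaces and hyperk\"ahler varieties}
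\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Take a family of automorphisms with positive entropy of K3 surfaces or of projective hyperk\"ahler varieties, and a non-isotrivial pull-back of this family to a curve $B$. We prove that the marked points whose canonical height is small compared with the degree of the Hodge bundle lie in a proper invariant closed subset of bounded degree. The constants depend on $B$ only through its gonality.

This gives a lower bound of Lang--Silverman type for the height of a marked point with Zariski dense orbit. For K3 and Enriques surfaces, it also gives the function field analogue of the Morton--Silverman uniform boundedness conjecture.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and motivation}
Over a complex function field there are infinitely many points of bounded height, so finiteness statements in dynamics have to come from non-isotriviality. Such statements were proved by Baker \cite{Baker} for rational maps of $\Pbb^1$ and by Gauthier and Vigny \cite{GV} for polarized endomorphisms; see also \cite{ZhangGap}. Zhang \cite{Zhang} treated families of hyperbolic automorphisms, that is, automorphisms with positive entropy, of projective surfaces and hyperk\"ahler varieties. Outside an invariant closed subset, the canonical height of a marked point is either zero or larger than some $\varepsilon_f>0$. If the family is not birationally isotrivial, the marked points of height zero are not Zariski dense, and on surfaces those outside the periodic curves are periodic.

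These results concern one family over one base. They do not say what happens to $\varepsilon_f$, or to the periods, when the base varies. Two central conjectures of arithmetic dynamics predict the answer. By analogy with the conjecture of Morton and Silverman \cite{MS}, the number of rational periodic points should be bounded in terms of the gonality of the base. By analogy with the conjecture of Lang and Silverman, the canonical height of a point with dense orbit should be at least proportional to the height of the variety.

Over function fields, the case of elliptic curves is classical \cite{HS,Abr}. Looper and Yap \cite{LY} recently proved both conjectures for abelian varieties, and Gao and Gu \cite{GG} found a second proof. Uniform boundedness was proved by Doyle and Poonen \cite{DP} for unicritical polynomials. Ji and Xie \cite{JX} proved it along one-parameter families of rational maps, and obtained a version for one-parameter families of endomorphisms of $\Pbb^N$ that have bifurcations. These works rely on a group law or on a polarized endomorphism, and neither is available on a general K3 surface.

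The goal of this paper is to prove uniform statements for hyperbolic automorphisms of K3 surfaces and hyperk\"ahler varieties, in families with any number of parameters.

\subsection{Some definitions and notations}
\subsubsection*{Two hypotheses}
Let $\Lambda$ be a smooth complex quasi-projective variety. Let $\pi\colon X\to\Lambda$ be a smooth projective morphism with connected fibers of dimension $d\geq2$, with a fixed embedding $X\subset\Pbb^N\times\Lambda$. Let $f$ be an automorphism of $X$ with $\pi\circ f=\pi$. We make two assumptions; the second is the hypothesis of the same name in \cite{Zhang}.
\begin{enumerate}
\item[(H0)] Every fiber $X_t$ has numerically trivial canonical class, and $H^1(X_t,\Ocal)=0$.
\item[(H1)] There are real numbers $\lambda_\pm>1$ and classes $D^\pm\in\Pic(X)_\R$ such that $(f^{\pm1})^*D^\pm=\lambda_\pm D^\pm$ up to pull-backs from $\Lambda$. On every fiber, $D^+$ and $D^-$ are nef and $D^++D^-$ is big.
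\end{enumerate}

\subsubsection*{Marked points and heights}
Let $B$ be a smooth complex projective curve, $K=\C(B)$ and $s\in\Lambda(K)$. Denote by $(X_s,f_s)$ the pull-back of the family to $K$. A \emph{marked point} is a point $\sigma\in X_s(K)$. Its \emph{canonical height} is
\[
\hhat(\sigma)=\hhat^+(\sigma)+\hhat^-(\sigma),\qquad \hhat^\pm(\sigma)=\lim_{j\to+\infty}\lambda_\pm^{-j}\,h_{D^\pm}(f_s^{\pm j}\sigma),
\]
where Weil heights are computed as degrees on $B$. It vanishes at periodic points.

Let $B'\to B$ be a finite cover over which the canonical cover of $X_s$ has a semistable model $\varpi\colon\mathcal X\to B'$. The \emph{Hodge height} of $s$ is
\[
\hH(s)=\frac{\deg\varpi_*\omega_{\mathcal X/B'}}{\deg(B'/B)} .
\]
It is the analogue of the stable Faltings height. It is positive unless $X_s$ is \emph{isotrivial}, that is, becomes constant over $\overline K$. Under (H0) the automorphism group of $X_s$ is discrete, so $X_s$ is isotrivial if and only if the pair $(X_s,f_s)$ is.

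\subsection{Uniform sparsity}
\begin{thm}[cf.\ Proposition~\ref{prop:sparse}]\label{thm:main}
Let $(\pi,f)$ satisfy \textup{(H0)} and \textup{(H1)}, and let $\gamma\geq1$. There is a constant $C=C(\pi,f,D^\pm,\gamma)$ with the following property. Let $B$ be a curve of gonality at most $\gamma$, and let $s\in\Lambda(\C(B))$ be such that $X_s$ is not isotrivial. Then $\hH(s)\geq1/C$, and there is a closed subset $Z_s\subsetneq X_s$ such that
\begin{itemize}
\item $f_s(Z_s)=Z_s$, and the sum of the degrees of the components of $Z_s$ is at most $C$;
\item $Z_s$ contains every marked point $\sigma$ with $\hhat(\sigma)\leq\hH(s)/C$.
\end{itemize}
\end{thm}

The constant does not depend on the genus of $B$, on the degree of $s$, or on the number of singular fibers. The first consequence is a bound of Lang--Silverman type.

\begin{cor}\label{cor:LS}
In the situation of Theorem~\ref{thm:main}, every marked point $\sigma$ with Zariski dense orbit satisfies
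\[
\hhat(\sigma)\geq C^{-2}\max\{1,\hH(s)\}.
\]
\end{cor}

The second is uniform boundedness for surfaces.

\begin{thm}\label{thm:surface}
In the situation of Theorem~\ref{thm:main}, suppose that the fibers are K3 or Enriques surfaces. Outside the $f_s$-periodic curves, there are at most $C$ marked points with $\hhat(\sigma)\leq\hH(s)/C$, and each of them is periodic of period at most $C$. In particular, $f_s$ has at most $C$ periodic points in $X_s(\C(B))$ outside its periodic curves.
\end{thm}

One may take for $B$ the normalization of a curve of periodic points in $X$. Theorem~\ref{thm:surface} then says that the gonality of such curves tends to infinity with the period, provided that they lie over non-isotrivial subfamilies and are not contained in the periodic curves of the fibers.

We do not treat rational surfaces, and in dimension larger than two we do not describe the components of $Z_s$. The constant $C$ is not effective.

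\subsection{Strategy of the proof}
Suppose that Theorem~\ref{thm:main} fails along a sequence of curves. An ultraproduct turns this sequence into a single system with a Zariski dense set of points of negligible height. After a Weil restriction, these points are rational curves. We study the differential equations that they satisfy, in three steps.

First, the $1$-forms modulo those that vanish on the velocities of these curves form a bundle with no subbundle of positive degree (Proposition~\ref{prop:taut}). Second, on a suitable model, logarithmic forms are sections of this bundle up to an arbitrarily small error (Proposition~\ref{prop:log}). This is why the number of singular fibers plays no role. Third, the forms that do vanish on the velocities make up an invariant sheaf, and invariance forces it to be a direct factor on which the Kodaira--Spencer map vanishes (Proposition~\ref{prop:factor}). The complementary factor then carries the whole Hodge height, which contradicts the first two steps.

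The first step combines Bogomolov's method of symmetric differentials \cite{Bog} with Siu's inequality, used as in Yuan's equidistribution theorem \cite{Yuan}. The second was suggested by Temkin's seminorm on differential forms \cite{Tem}. Ultrafilters and Weil restriction are also used in \cite{LY}, and our normalization of the ultraproduct comes from the theory of globally valued fields \cite{GVF}. The contraction that makes $D^++D^-$ ample is used in \cite{LS}. Our proof does not depend on the finiteness theorems quoted above.

\subsection{Examples}
Hypothesis (H0) holds for K3 surfaces, Enriques surfaces and projective hyperk\"ahler varieties. For hyperbolic automorphisms of these varieties, (H1) holds after stratifying $\Lambda$ and taking finite covers; see \cite{Kawaguchi,LS,Zhang}. Such covers multiply the gonality by a bounded factor.

For a concrete case, consider the Wehler surfaces of \cite{Sil}. They are the smooth intersections of two divisors of types $(1,1)$ and $(2,2)$ in $\Pbb^2\times\Pbb^2$ on which both projections are finite, and $f$ is the composition of the two covering involutions. Here $\lambda_\pm=7+4\sqrt3$ and $D^++D^-$ is ample, so there is no periodic curve. By Theorem~\ref{thm:surface}, the number of $\C(B)$-rational periodic points on a non-isotrivial Wehler surface is bounded in terms of the gonality of $B$ alone.

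\section{Limits of function fields}
\subsection{Scales}
Fix a non-principal ultrafilter on the positive integers. The expression ``almost all $n$'', limits in $n$, and the symbols $O$ and $o$ for sequences all refer to it.

Let $K_0=\C(t)$, and normalize heights on $\overline{K_0}$ so that the height of $a\in K_0$ is its degree. Let $F_0$ be the ultrapower of $K_0$. Its algebraic closure $\overline{F_0}$ consists of the classes of sequences $(a_n)$ in $\overline{K_0}$ of bounded degree over $K_0$. A variety, a morphism or a coherent sheaf over $\overline{F_0}$ is defined over a finitely generated $\C$-algebra. It therefore has specializations over $\overline{K_0}$ for almost all $n$. We mark them with the subscript $n$; they inherit its constructible properties.

A \emph{scale} is a sequence of real numbers $h_n$ bounded below by a positive constant. Given a scale, put
\[
k=\{a\in\overline{F_0}\mid a_n\text{ has height }O(h_n)\},\qquad k_0=k\cap F_0 .
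\]
Comparing the height of an element with that of its minimal polynomial, we see that $k$ is an algebraic closure of $k_0$ and that $k_0$ is algebraically closed in $F_0$. Both fields are stable under $\delta=d/dt$. The field $k$ is abstractly isomorphic to $\C$, so the theorems of complex algebraic geometry apply over it.

\subsection{Models and intersection numbers}
A \emph{base} is a smooth complex projective variety $S$ with an inclusion $\C(S)\subset k_0$, such that the elements $t$ and $(t^{\lceil h_n\rceil})_n$ lie in $\C(S)$ and define morphisms $S\to\Pbb^1$. Every finite subset of $k_0$ lies in the function field of a base. For almost all $n$, the inclusion defines a section $\iota_n\colon\Pbb^1\to S$ of the first morphism. A given proper closed subset of $S$ contains almost none of the curves $\iota_n$, and a given divisor has degree $O(h_n)$ on them. The pull-back $\Phi$ of $\Ocal(1)$ by the second morphism is nef, and $\Phi\cdot\iota_n=\lceil h_n\rceil$.

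Let $Z$ be an integral projective $k_0$-variety of dimension $r$. A \emph{model} of $Z$, or of its function field, is a surjective morphism $\pi\colon\Zcal\to S$ from a complex projective variety to a base, whose generic fiber becomes integral and birational to $Z$ over $k_0$. We freely pass to higher models, by enlarging the base or by blowing up, and we keep the same notation for pull-backs of divisors. Let $\Zcal_n\subset\Zcal$ be the component of $\pi^{-1}(\iota_n(\Pbb^1))$ that dominates $\iota_n(\Pbb^1)$. For $M_0,\dots,M_r\in\Pic(\Zcal)_\R$, set
\[
\lb M_0\cdots M_r\rb=\lim_n\frac{M_0\cdots M_r\cdot\Zcal_n}{h_n}.
\]
This number is unchanged on higher models. It is finite: after a blow-up of $S$ the morphism $\pi$ is flat, and the numerator is then the degree on $\iota_n$ of a fixed class on $S$. A $k_0$-point $z$ of the generic fiber defines curves $z_n\colon\Pbb^1\to\Zcal_n$ above $\iota_n$.

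We need a version of Siu's inequality that is uniform in $n$.

\begin{lem}\label{lem:Siu}
Suppose that the generic fiber $Z$ of $\Zcal$ is geometrically integral of dimension $r\geq1$. Let $A,A'$ be nef classes on $\Zcal$ with $\lb A^{r+1}\rb>(r+1)\lb A^rA'\rb$. Then every Zariski dense subset of $Z(k_0)$ contains a point $z$ such that $(A-A')\cdot z_n\geq0$ for almost all $n$.
\end{lem}
\begin{proof}
We may assume that $\pi$ is flat. Let $H$ be ample and $\varepsilon$ small, and replace $A$ and $A'$ by ample $\Q$-classes close to $A+\varepsilon H$ and $A'+2\varepsilon H$. This preserves the strict inequality and decreases $A-A'$ by an ample class. After scaling, both classes are very ample.

For large $l$, the sheaf $\pi_*\Ocal(lA)$ is locally free and commutes with base change. Its first Chern class is a polynomial in $l$ with leading term $\pi_*(A^{r+1})\,l^{r+1}/(r+1)!$, see \cite{KM}. A vector bundle on $\Pbb^1$ has at least as many independent sections as its degree. Hence
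\[
\lim_n\frac{h^0(\Zcal_n,lA)}{h_n}\geq\frac{\lb A^{r+1}\rb}{(r+1)!}\,l^{r+1}-O(l^r).
\]
Let $G_n$ be a general member of $|A'|$ on $\Zcal_n$; it is integral. Induction on general hyperplane sections gives
\[
h^0(G_n,lA)\leq(A^r\cdot G_n)\binom{l+r-1}{r}+\binom{l+r-1}{r-1}.
\]
Moreover $h^0(\Zcal_n,l(A-A'))\geq h^0(\Zcal_n,lA)-l\,h^0(G_n,lA)$. So for one fixed large $l$ and almost all $n$, the class $l(A-A')$ has a nonzero section on $\Zcal_n$. These sections define a nonzero section on $Z_{F_0}$. A dense set of $k_0$-points remains dense over $F_0$, and any point at which this section does not vanish has the required property.
\end{proof}

\section{Geometric canonical height functions}
A \emph{hyperbolic system} over a field of characteristic zero consists of a normal geometrically integral projective variety $Y$ of dimension $r\geq1$, an automorphism $g$, and classes $D^\pm\in\Pic(Y)_\R$ such that
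\[
(g^{\pm1})^*D^\pm=\mu_\pm D^\pm\ \text{ with }\mu_\pm>1,\qquad L\coloneqq D^++D^-\ \text{ is ample}.
\]
An \emph{eigenclass} is a class $P\in\Pic(Y)_\R$ with $g^*P=\mu_+P$ or $g^*P=\mu_-^{-1}P$.

\begin{lem}\label{lem:degree}
Let $M$ be a Weil divisor on $Y$ with $g^*M\sim M$. Then $M\cdot P_1\cdots P_{r-1}=0$ whenever the $P_i$ are sums of eigenclasses. In particular, no $g$-invariant closed subset has a component of codimension one.
\end{lem}
\begin{proof}
Since $L^r>0$ and $g$ preserves intersection numbers, $\mu_+^{a_0}=\mu_-^{b_0}$ for some integers with $a_0+b_0=r$. If a product of $M$ with $r-1$ eigenclasses were nonzero, we would also have $\mu_+^a=\mu_-^b$ with $a+b=r-1$. The integers $a_0-a$ and $b_0-b$ would then be both positive, both negative or both zero, although their sum is $1$. The last assertion follows from the ampleness of $L$.
\end{proof}

Over a function field, canonical heights $\hhat^\pm$ and $\hhat$ are defined as in the introduction. We have $\hhat^\pm=\lim_j\mu_\pm^{-j}h_L\circ g^{\pm j}\geq0$. Hence $\hhat\circ g^{\pm1}\leq\max(\mu_+,\mu_-)\,\hhat$.

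\emph{For the rest of this section and the next one, $(Y,g,D^\pm)$ is a hyperbolic system over $k_0$.}

\begin{prop}\label{prop:nef}
There are a base $S$, an effective divisor $\Delta$ on $S$, numbers $\varepsilon_j\to0$, normal models $\Ycal_j\to S$ with generic fiber $Y$, each dominating the previous one, and nef classes $\Lcal_j$ on $\Ycal_j$ extending $L$, with the following properties.
\begin{enumerate}
\item For $i\geq j$, the class $\Lcal_i-\Lcal_j$ is represented by an $\R$-Cartier divisor lying between $-\varepsilon_j\pi^*\Delta$ and $\varepsilon_j\pi^*\Delta$.
\item For $y\in Y(k_0)$ and almost all $n$, we have $|\Lcal_j\cdot y_n-\hhat(y_n)|\leq\varepsilon_j\,\Delta\cdot\iota_n$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $L$ is a positive combination of very ample classes, there is a model $\Ycal_0$ with extensions $\mathcal D^\pm$ of $D^\pm$ whose sum $\Lcal_0$ is nef. Let $\Ycal_j$ be the normalized closure of the graph of $(g^i)_{|i|\leq j}$, and put
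\[
\Lcal_j=\frac{\mu_+^{-j}(g^j)^*\Lcal_0+\mu_-^{-j}(g^{-j})^*\Lcal_0}{1+(\mu_+\mu_-)^{-j}} .
\]
This class is nef and restricts to $L$ on $Y$. The classes $g^*\mathcal D^+-\mu_+\mathcal D^+$ and $g^*\mathcal D^--\mu_-^{-1}\mathcal D^-$, and their analogues for $g^{-1}$, are trivial on $Y$. They are therefore represented by divisors lying between $\pm\pi^*\Delta$, for a suitable $\Delta$. These bounds are preserved by $g^*$, and (1) follows by summing geometric series. Assertion (2) is the same estimate on the curve $y_n$.
\end{proof}

The same summation applies to a system defined over a finite extension of $k_0$. It shows that $\hhat$ differs by $O(h_n)$ from a Weil height attached to $L$ and to a fixed model. As $L$ is ample,
\begin{equation}\label{eq:rational}
\text{every point over $\overline{F_0}$ with $\hhat(y_n)=O(h_n)$ is defined over $k$.}
\end{equation}
We call $y$ \emph{small} if $\hhat(y_n)=o(h_n)$. The set of small points is invariant under $g^{\pm1}$. With $c_\Delta=\lim_n\Delta\cdot\iota_n/h_n$, every small point of $Y(k_0)$ satisfies
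\begin{equation}\label{eq:small}
\lim_n\frac{\Lcal_j\cdot y_n}{h_n}\leq c_\Delta\varepsilon_j .
\end{equation}

Let $M_1,\dots,M_a$ be classes that are nef on the fibers of a model of relative dimension $a$ dominating $\Ycal_i$. By Proposition~\ref{prop:nef}(1), for $i\geq j$,
\begin{equation}\label{eq:Cauchy}
|\lb(\Lcal_i-\Lcal_j)M_1\cdots M_a\rb|\leq c_\Delta\varepsilon_j\,(M_1\cdots M_a)_\eta,
\end{equation}
where the last number is computed on the generic fiber. Thus brackets involving powers of $\Lcal_j$ converge as $j\to\infty$. We denote the limit by writing $L$ in place of $\Lcal_j$. On a model of $Y$, we have $\lb G\cdot L^r\rb\geq0$ for every effective divisor $G$.

Subsets of codimension two are negligible, in the following sense.

\begin{lem}\label{lem:codim}
Let $J\subset\Ocal_Y$ be the ideal generated by two sections of a very ample line bundle whose divisors have no common component. For every $\varepsilon>0$, some model of $Y$ carries an effective Cartier divisor $\Theta$ whose ideal on the generic fiber is generated by $J$ and such that $\lb\Theta\cdot L^r\rb\leq\varepsilon$.
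\end{lem}
\begin{proof}
We may assume that the line bundle and the ideal extend to $\Acal$ and $\Jcal$ on $\Ycal_0$, with $\Acal$ and $\Jcal\otimes\Acal$ generated over $S$. For an effective divisor $\Delta'$ on the base, put $\Jcal'=\Jcal+\Ocal(-\pi^*\Delta')$. On a model where both ideals become invertible, put $\Theta=\dv\Jcal-\dv\Jcal'$.

The classes $\Acal-\dv\Jcal'$ and $\Acal-\dv\Jcal$ are nef on the fibers, their difference is $\Theta$, and their restrictions to the generic fiber do not depend on $\Delta'$. By \eqref{eq:Cauchy}, there is a $j$ such that $|\lb\Theta\cdot L^r\rb-\lb\Theta\cdot\Lcal_j^r\rb|\leq\varepsilon$ for every $\Delta'$.

After blowing up $S$, the closure $\mathcal T\subset\Ycal_j$ of the subscheme defined by $J$ is flat over $S$. Its ideal $\mathcal I$ agrees with $\Jcal$ on the generic fiber. So we can choose $\Delta'$ with $\mathcal I\cdot\Ocal(-\pi^*\Delta')\subset\Jcal$, and then $\Theta\leq\dv\mathcal I$. The part of $\mathcal T$ above $\iota_n$ has dimension at most $r-1$. Hence $\lb\Theta\cdot\Lcal_j^r\rb=0$.
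\end{proof}

\section{Differential equations of small marked points}
In this section we assume that the set $\Sigma\subset Y(k_0)$ of small points is Zariski dense.

\subsection{Forms vanishing on the velocities}
For a field extension $E$ of $k_0$, let $W_E$ be the quotient of $\Omega_{E/\C}$ by the relations $da=\delta(a)\,dt$, for $a\in k_0$. There is an exact sequence
\[
0\to E\,dt\to W_E\to\Omega_{E/k_0}\to0 .
\]
The formation of $W_E$ commutes with algebraic extensions. From now on $E=k_0(Y)$. A form $\omega=\sum a_i\,db_i\in W_E$ can be evaluated at any $y\in Y(k_0)$ outside a proper closed subset, by the formula
\[
\omega(y)=\sum a_i(y)\,\delta(b_i(y)).
\]
In other words, $\omega(y)_n=y_n^*\omega/dt$. Let $\Ncal\subset W_E$ be the subspace of forms that vanish at all points of $\Sigma$ outside some proper closed subset. Since $\Sigma$ is dense and invariant, $dt\notin\Ncal$ and $g^*\Ncal=\Ncal$.

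Fix a smooth model $\Ycal$ of $Y$. Let $E'/E$ be a finite extension and $Q$ a subquotient of $W_{E'}$. The sheaf $\Omega_\Ycal\oplus\Ocal_\Ycal\,dt$ generates $W_{E'}$. By taking the closure of a graph in a flag bundle, we find a model of $E'$ over $\Ycal$ on which $W_{E'}$ extends to a locally free quotient of the pull-back of $\Omega_\Ycal\oplus\Ocal_\Ycal\,dt$, and $Q$ extends to a quotient $\Qcal$ of two subbundles. Define
\[
\deg_\Ycal Q=\frac{\lb c_1(\Qcal)\cdot L^r\rb}{[E':E]} .
\]
This number depends only on $Q$ and $\Ycal$. It is additive in exact sequences, and invariant under field extension and Galois conjugation.

\begin{prop}\label{prop:taut}
For every finite extension $E'/E$, every subspace $Q$ of $W_{E'}/(E'\Ncal+E'dt)$ satisfies $\deg_\Ycal Q\leq0$.
\end{prop}
\begin{proof}
The line spanned by $dt$ in $W_E/\Ncal$ has non-negative degree, because $dt$ is a global section. So it suffices to treat subspaces $Q$ of $W_{E'}/E'\Ncal$. Suppose that one of them has positive degree.

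\smallskip\noindent\emph{Step 1: choice of $Q$.}
We may assume that $E'/E$ is Galois and that $Q$ has minimal dimension. Then every nonzero quotient of $Q$ has positive degree. The sum of the conjugates of $Q$ has a filtration whose graded pieces receive generically bijective bundle maps from quotients of these conjugates. This sum therefore has positive degree, and it is defined over $E$. We may thus assume that $E'=E$. We again choose $Q$ of minimal dimension, so that every nonzero quotient of $Q$ has degree at least $\deg_\Ycal Q>0$.

\smallskip\noindent\emph{Step 2: the velocities have non-positive degree.}
By the definition of $\Ncal$, evaluation at $y$ is a nonzero linear form on $Q$ for a dense set of $y\in\Sigma$. It then defines a $k_0$-point $z(y)$ of the bundle $\Pbb(\Qcal)$ of one-dimensional quotients. Let $Z$ be a component of the closure of these points that dominates $Y$, and let $e=\dim Z-r$. The variety $Z$ is geometrically integral, since its rational points are dense. Choose a smooth model $\Ycal'$ of $Y$ on which $\Qcal$ is defined and over which the closure $\Zcal\subset\Pbb(\Qcal)$ of $Z$ is flat. Let $\rho\colon\Zcal\to\Ycal'$ be the projection and $\xi=c_1(\Ocal(1))$.

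The form $dt$ has no zero on $\Pbb^1$. Hence $\omega\mapsto y_n^*\omega/dt$ maps $y_n^*(\Omega_\Ycal\oplus\Ocal\,dt)$ to $\Ocal_{\Pbb^1}$. For $y$ outside a proper closed subset, it induces a nonzero map $y_n^*\Qcal\to\Ocal_{\Pbb^1}$, whose image is the pull-back of $\Ocal(1)$ by $z(y)_n$. Therefore
\begin{equation}\label{eq:taut}
\xi\cdot z(y)_n\leq0\quad\text{for almost all }n.
\end{equation}

\smallskip\noindent\emph{Step 3: $\lb\xi^{e+1}L^r\rb>0$.}
The linear form $M\mapsto\lb M\cdot L^r\rb$ is a curve class $\alpha$ on $\Ycal'$. It is non-negative on effective divisors, that is, movable. On a higher model, the determinant of a torsion-free quotient of $\Qcal$ exceeds that of the corresponding quotient bundle by an effective divisor. By Step 1, the minimal slope $\mu$ of $\Qcal$ with respect to $\alpha$ is thus positive.

For a movable class on a complex projective manifold, the minimal slope of a tensor product of vector bundles is the sum of the minimal slopes \cite[Theorem 4.2]{GKP}. So every quotient of $\Sym^l\Qcal$ has slope at least $l\mu$. For large $l$, the bundle $\rho_*\Ocal_\Zcal(l)$ is such a quotient. Its rank is a polynomial of degree $e$ in $l$, and its $\alpha$-degree is $\lb\xi^{e+1}L^r\rb\,l^{e+1}/(e+1)!+O(l^e)$. This proves the claim.

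\smallskip\noindent\emph{Step 4: contradiction.}
Choose $H$ ample on $\Ycal'$ such that $\xi+H$ is nef on $\Zcal$. For $m,\varepsilon>0$ put
\[
A=\xi+H+m\Lcal_j,\qquad A'=H+\varepsilon\Phi .
\]
As $j\to\infty$, the number $\lb A^{r+e+1}\rb-(r+e+1)\lb A^{r+e}A'\rb$ converges to a polynomial in $m$. Products containing $r+2$ classes pulled back from models of $Y$ vanish. Hence this polynomial has degree at most $r+1$, the coefficient of $m^{r+1}$ is non-negative, and the coefficient of $m^r$ is
\[
\binom{r+e+1}{r}\Big(\lb\xi^{e+1}L^r\rb-(e+1)\,\varepsilon\,\lb\xi^e\,\Phi\,L^r\rb\Big).
\]
Fix $\varepsilon$ so small that this is positive, and then $m$ so large that the polynomial is positive. For every large $j$, Lemma~\ref{lem:Siu} gives a point $z(y)$ which satisfies \eqref{eq:taut} and
\[
(\xi+m\Lcal_j-\varepsilon\Phi)\cdot z(y)_n\geq0\quad\text{for almost all }n.
\]
Dividing by $h_n$ and using \eqref{eq:small}, we get $m\,c_\Delta\varepsilon_j\geq\varepsilon$. This is false for large $j$.
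\end{proof}

\subsection{Logarithmic forms}
Let $\beta$ be a relative $q$-form on a variety over the function field of a curve $B'$, and let $v\in B'$. We say that $\beta$ is \emph{logarithmic at $v$} if, on every normal model over $B'$, it is a relative logarithmic form at the generic point of each component of the fiber over $v$. Logarithmic forms pull back to logarithmic forms. So $\beta$ is logarithmic at $v$ if it is the pull-back, by a dominant rational map, of a section of $\Omega^q_{\mathcal X/B'}(\log)$ near the fiber over $v$ of a semistable family $\mathcal X\to B'$.

A \emph{quasi-\'etale cover} is a finite surjective morphism of normal varieties that is \'etale in codimension one.

\begin{prop}\label{prop:log}
Let $Y'\to Y_k$ be a quasi-\'etale cover, let $1\leq q\leq r$ and $\varepsilon>0$. There are a smooth model $\Ycal$ of $Y$ and an effective divisor $G$ on $\Ycal$, with $\lb G\cdot L^r\rb\leq\varepsilon$, such that the following holds for almost all $n$.

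Let $B'$ be a finite cover of $\Pbb^1$ over which $Y'_n$ is defined, and let $\beta$ be a regular $q$-form on the smooth locus of $Y'_n$ which is logarithmic at $v\in B'$. On any normal model of $Y'_n$ over $B'$ that dominates $\Ycal_n$, near the fiber over $v$, the form $\beta$ lies in the image of the pull-back of $\Omega^q_\Ycal(G)$.
\end{prop}
\begin{proof}
Choose an ideal $J$ as in Lemma~\ref{lem:codim}, outside whose zero set $Y$ is smooth and $Y'\to Y_k$ is \'etale. For some $c\geq1$, the ideal $J^c$ multiplies the reflexive $q$-forms on $Y'$ into the image of the pull-back of $\Omega^q_{Y/k_0}$. Take $\Theta$ as in that lemma, with $\lb\Theta\cdot L^r\rb\leq\varepsilon/2c$.

By \cite[Theorem 2.1]{AK}, there is a smooth model $\pi\colon\Ycal\to S$, dominating $\Ycal_0$ and the model of $\Theta$, which is a toroidal morphism for simple normal crossing boundaries. Discard the horizontal boundary components. Then $\pi$ is log smooth for a boundary $\partial S$ and its reduced preimage $\partial\Ycal$. The sheaf $\Omega^{\log}$ of relative logarithmic $1$-forms is locally free of rank $r$, and is compatible with blow-ups of strata of $\partial\Ycal$.

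\smallskip\noindent\emph{Step 1: $\beta$ is a section of the pull-back of $(\bigwedge^q\Omega^{\log})(c\Theta)$.}
It suffices to check this at the prime divisors of the normalization of $\Ycal_n$ in the function field of $Y'_n$. For horizontal divisors it follows from the choice of $c$. Log smoothness is stable under base change, so the normalization of $\Ycal_n$ is log smooth over $\Pbb^1$, and its relative logarithmic $1$-forms are the pull-back of $\Omega^{\log}$ \cite{Kato}. Finite covers are tamely ramified, so the same description holds at the generic point of each vertical divisor of the cover. There, the claim follows from the definition of a logarithmic form.

\smallskip\noindent\emph{Step 2: from logarithmic forms to regular forms.}
Fix an integer $M$. Call a component of $\partial\Ycal$ \emph{light} if its multiplicity in $\pi^*\partial S$ is at most $M$. As long as two light components meet, blow up their intersection. Each new component is a toroidal divisor of multiplicity at most $2M$. There are only finitely many such divisors, so the process stops. Let $G_0$ be the reduced sum of the components that are not light. Then $G_0\leq M^{-1}\pi^*\partial S$.

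Near a point of $\partial\Ycal$, choose coordinates $x_1,\dots,x_a,u_1,\dots,u_b$ such that $\partial\Ycal=\{x_1\cdots x_a=0\}$ and the components $\{x_i=0\}$ with $i\geq2$ are not light. An equation of $\pi^*\partial S$ is a unit times $\prod x_i^{m_i}$, with $m_1\geq1$, and its logarithmic differential vanishes in $\Omega^{\log}$. Hence $\Omega^{\log}$ is generated by the $dx_i/x_i$ with $i\geq2$ and the $du_l$. It follows that $\Omega^{\log}(-G_0)$ lies in the image of $\Omega_\Ycal$.

We conclude by taking $G=c\Theta+qG_0$, with $M$ so large that $q\lb\pi^*\partial S\cdot L^r\rb\leq M\varepsilon/2$.
\end{proof}

\section{Invariant sheaves of differentials}
In this section all varieties are defined over $k$. On the smooth locus of such a variety $X'$, the construction of $W$ gives a locally free sheaf $\Wcal_{X'}$ and an exact sequence
\[
0\to\Ocal_{X'}\,dt\to\Wcal_{X'}\to\Omega_{X'/k}\to0 .
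\]
It is functorial in $X'$, and it specializes to the sheaf of $1$-forms on the total space of the family $X'_n$.

We use the singular Beauville--Bogomolov decomposition \cite[Theorem 1.5]{HP}; see also \cite{GGK}. A projective variety with canonical singularities and numerically trivial canonical class has a quasi-\'etale cover
\begin{equation}\label{eq:BB}
X^\sharp=A\times X_1\times\dots\times X_m .
\end{equation}
Here $A$ is an abelian variety. Each $X_i$ has dimension at least two, canonical singularities, trivial canonical sheaf and $H^1(X_i,\Ocal)=0$, and its reflexive cotangent sheaf $\Omega_{X_i}$ is stable with respect to every product of ample classes.

\begin{prop}\label{prop:factor}
Let $p\colon Y\to X'$ be a surjective equivariant morphism of hyperbolic systems with the same $\mu_\pm$. Suppose that $X'$ has canonical singularities and numerically trivial canonical class. Let $\Ncal\subset W_{k(Y)}$ be a $g$-invariant subspace that does not contain $dt$.

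Then $p$ lifts to a surjective morphism $Y'\to X^\sharp$ between quasi-\'etale covers, with $X^\sharp$ as in \eqref{eq:BB}, and there are a subspace $V\subset H^0(A,\Omega_A)$ and a subset $I\subset\{1,\dots,m\}$ such that the sheaf
\[
\overline\Kcal=(V\otimes\Ocal)\oplus\bigoplus_{i\in I}\Omega_{X_i}\ \subset\ \Omega_{X^\sharp}
\]
has the following properties.
\begin{enumerate}
\item It spans the kernel of the natural map from $\Omega_{X^\sharp}\otimes k(Y')$ to the quotient of $W_{k(Y')}$ by $\Ncal$ and $dt$.
\item On the smooth locus of $X^\sharp$, the inclusion $\overline\Kcal\subset\Omega_{X^\sharp}$ lifts to $\Wcal_{X^\sharp}$.
\end{enumerate}
\end{prop}
\begin{proof}
The Stein factorization of $p$ is a hyperbolic system, and its ramification divisor over $X'$ is invariant. By Lemma~\ref{lem:degree} this divisor is zero, so the Stein factorization is a quasi-\'etale cover of $X'$. We may therefore assume that $p$ has connected fibers. By the same lemma, the preimage of the singular locus of $X'$ has codimension at least two in $Y$. Write $r=\dim Y$, $d=\dim X'$, and $L_Y$, $L_{X'}$ for the two ample classes.

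Let $\Kcal\subset p^*\Wcal_{X'}$ be the saturated subsheaf formed by the elements of $\Ncal$. We claim that it is the pull-back of a subsheaf of $\Wcal_{X'}$. This is clear if $r=d$. Otherwise, note that the Weil divisor class $M=\det(p^*\Wcal_{X'}/\Kcal)$ is $g$-invariant. By Lemma~\ref{lem:degree},
\[
M\cdot(p^*L_{X'})^d\cdot L_Y^{r-d-1}=0,
\]
so $M$ has degree zero on a general fiber of $p$. On that fiber $p^*\Wcal_{X'}$ is trivial, and a torsion-free quotient of degree zero of a trivial bundle is constant. This proves the claim.

We now regard $\Kcal$ as a saturated subsheaf of $\Wcal_{X'}$. It is invariant, so it has degree zero with respect to $L_{X'}$, again by Lemma~\ref{lem:degree}. Pull it back to a cover \eqref{eq:BB}. Let $Y'$ be the normalization of a component of $Y\times_{X'}X^\sharp$ that dominates $Y$. It is quasi-\'etale over $Y$, since $X^\sharp$ is \'etale over the smooth locus of $X'$.

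As $dt\notin\Ncal$, the sheaf $\Kcal$ injects into $\Omega_{X^\sharp}$. Let $\overline\Kcal$ be the saturation of its image. Then (1) holds by the definition of $\Kcal$. Moreover $\deg\overline\Kcal\geq\deg\Kcal=0$, with equality only if $\Kcal\to\overline\Kcal$ is an isomorphism in codimension one.

The pull-back of $L_{X'}$ is numerically a sum of ample classes coming from the factors. So $\deg\overline\Kcal$ is a positive combination of the degrees of $\overline\Kcal$ on general slices parallel to the factors. On such a slice, $\Omega_{X^\sharp}$ is trivial or is the sum of a trivial sheaf and the stable sheaf $\Omega_{X_i}$. These degrees are therefore at most zero, and so they all vanish. In particular $\Kcal\to\overline\Kcal$ is an isomorphism of reflexive sheaves, which gives (2).

Finally, a saturated subsheaf of degree zero of $\Ocal^a\oplus\Omega_{X_i}$ is the sum of a constant subsheaf and of either $0$ or $\Omega_{X_i}$. Hence $\overline\Kcal$ is the sum of some of the $\Omega_{X_i}$ and of a subsheaf of the trivial bundle $\Omega_A$. The latter has degree zero, so it is constant.
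\end{proof}

\section{Sparsity of small marked points}
\subsection{Hodge bundles}
Let $T$ be a smooth projective variety over the function field of a curve $B'$, with a semistable model $\varpi\colon\mathcal T\to B'$. Put $\mathcal E^q(T)=\varpi_*\Omega^q_{\mathcal T/B'}(\log)$. We use three standard facts.
\begin{enumerate}
\item[(a)] The bundle $\mathcal E^q(T)$ is the smallest piece of the Hodge filtration on Deligne's extension of $R^q\varpi_*\C$ \cite{Ste}. Consequently, it is a birational invariant, pull-back by a dominant map is an inclusion of subbundles, and the K\"unneth formula holds. For an abelian variety, $\mathcal E^q=\bigwedge^q\mathcal E^1$.
\item[(b)] A subbundle of $\mathcal E^q(T)$ killed by the Kodaira--Spencer map has degree at most zero \cite{Zuo}. This applies to any subbundle spanned by forms that lift to $q$-forms on the total space over a dense open subset of $B'$.
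\item[(c)] Let $S$ be a projective manifold. Consider a smooth projective family of manifolds with trivial canonical bundle over the complement of a simple normal crossing divisor in $S$, with unipotent local monodromies. If its Kodaira--Spencer map is generically injective, then the canonical extension of its Hodge line bundle is big \cite{Gri,Kaw}.
\end{enumerate}
Fact (c) shows in particular that $\hH(s)>0$ when $X_s$ is not isotrivial.

\subsection{A sequence of base changes}
Return to a family $(\pi,f)$ satisfying (H0) and (H1). Let $K_n\subset\overline{K_0}$ be extensions of $K_0$ of degree at most $\gamma$, and let $s_n\in\Lambda(K_n)$ be such that $X_{s_n}$ is not isotrivial. The ultraproduct $F$ of the $K_n$ is a finite extension of $F_0$. The $s_n$ define a point $s\in\Lambda(F)$, hence a pair $(X_s,f_s)$ over $F$. We normalize all heights over $K_0$, and put
\[
h_n=\frac{\hH(s_n)}{[K_n:K_0]} .
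\]

\begin{lem}\label{lem:descent}
The sequence $(h_n)$ is a scale. Over $\overline{F_0}$, the data $(X_s,f_s,D^\pm)$ descend to the corresponding field $k$.
\end{lem}
\begin{proof}
Among the algebraically closed subfields of $\overline{F_0}$ that contain $\C$ and to which $X_s$ descends, choose one of minimal transcendence degree. It is the algebraic closure of the function field of a complex projective manifold $S$, over a dense open subset of which $X_s$ spreads out. By minimality, this family has maximal variation. After an alteration of $S$, fact (c) applies to the canonical covers of its fibers, and gives a big line bundle $\mathcal H$ on $S$.

The inclusion $\C(S)\subset\overline{F_0}$ defines maps $B_n\to S$, where the curves $B_n$ have a fixed degree $e$ over $\Pbb^1$. The canonical extension commutes with pull-back, so $\mathcal H$ has degree $eh_n$ on $B_n$. Thus $h_n\geq1/e$. A multiple of $\mathcal H$ is the sum of an ample divisor and of an effective divisor, and the latter contains the image of almost no $B_n$. So ample divisors have degree $O(h_n)$ on $B_n$, which means that $\C(S)\subset k$.

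By (H0), the Picard scheme and the automorphism group of $X_s$ are discrete. Hence $f_s$ and $D^\pm$ descend as well.
\end{proof}

\begin{prop}\label{prop:sparse}
The set of points $x\in X_s(F)$ with $\hhat(x_n)=o(h_n)$ is invariant under $f_s^{\pm1}$ and is not Zariski dense.
\end{prop}
\begin{proof}
\emph{Step 1: contraction.}
We regard $X_s$ as a variety over $k$. Its canonical class is torsion and $D^++D^-$ is nef and big. By the base point free theorem for $\R$-divisors \cite[Theorem 3.9.1]{BCHM}, $D^++D^-$ is the pull-back of an ample class by a birational morphism $X_s\to X'$. The normal variety $X'$ has canonical singularities and torsion canonical class.

The contracted curves are those on which both $D^+$ and $D^-$ vanish, so $f_s$ induces an automorphism $f'$ of $X'$. The classes $D^\pm$ are linear combinations of $D^++D^-$ and of its pull-back by $f_s$, so they also descend. Thus $X'$ is a hyperbolic system, and canonical heights factor through it. This proves the invariance. Suppose from now on that the set is dense.

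\smallskip\noindent\emph{Step 2: Weil restriction.}
Enlarge $F$ by a finite extension, so that all the data above are defined over $F$ and the system $X'$ is defined over $k_1=F\cap k$. Since $k_0$ is algebraically closed in $F_0$, the extension $k_1/k_0$ is finite. By \eqref{eq:rational}, the small points of $X'(k_1)$ are dense.

Let $R$ be the Weil restriction of $X'$ from $k_1$ to $k_0$. Over $k$, it is the product of the conjugates of $X'$. With the restriction of $f'$ and the norms of $D^\pm$, it is a hyperbolic system over $k_0$. The identification $R(k_0)=X'(k_1)$ multiplies canonical heights by $[k_1:k_0]$.

The closure of the set of small points of $R(k_0)$ is invariant, and one of its components dominates $X'$. This component is geometrically integral, and it is preserved by an iterate $g$ of the automorphism. Its normalization $Y$ is a hyperbolic system over $k_0$ with a dense set of small points. It comes with a surjective morphism $p\colon Y_k\to X'$ that intertwines $g$ with an iterate of $f'$.

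Let $\Ncal$ be the space of forms defined in Section~4. Apply Proposition~\ref{prop:factor} to obtain $Y'$, $X^\sharp$, $V$ and $I$.

\smallskip\noindent\emph{Step 3: the complementary factor carries the Hodge height.}
For almost all $n$, choose a cover $B'_n\to\Pbb^1$, of degree $e_n$, over which the specializations of these objects are defined and over which resolutions of $X^\sharp_n$ and of its factors have semistable models. Let $\mathcal E$ be the bundle $\mathcal E^1$ of $A_n$, and $\mathcal V\subset\mathcal E$ the subbundle spanned by $V_n$. Let $\ell_i$ be the Hodge line bundle of top degree forms of $(X_i)_n$. The variety $X^\sharp$ dominates the canonical cover of $X_s$, so by (a),
\[
e_nh_n=\deg\mathcal E+\sum_{i=1}^m\deg\ell_i .
\]

By Proposition~\ref{prop:factor}(2), the forms in $V_n$ and the top degree forms of $(X_i)_n$, for $i\in I$, lift to the smooth locus of the total space of $X^\sharp_n$ over a dense open subset of $B'_n$. After shrinking this open subset, the total space has canonical singularities. Forms on the smooth locus of such a variety extend to any resolution \cite[Theorem 1.4]{GKKP}. By (a) and (b), we get $\deg\mathcal V\leq0$ and $\deg\ell_i\leq0$ for $i\in I$. Therefore the line bundle
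\[
\ell=\det(\mathcal E/\mathcal V)\otimes\bigotimes_{i\notin I}\ell_i
\]
satisfies
\begin{equation}\label{eq:Hodge}
\deg\ell\geq e_nh_n .
\end{equation}
In particular, the rank $q$ of $\Omega_{X^\sharp}/\overline\Kcal$ is positive.

\smallskip\noindent\emph{Step 4: contradiction.}
Let $r=\dim Y$, and let $(L^r)>0$ be the degree of $Y$. Apply Proposition~\ref{prop:log} to $Y'$, $q$ and $\varepsilon=(L^r)/2$, to obtain $\Ycal$ and $G$. Let $Q$ be the subspace spanned by the image of $\Omega_{X^\sharp}$ in the quotient of $W_{k(Y')}$ by $\Ncal$ and $dt$. It is defined over a finite extension of $k_0(Y)$, and it has dimension $q$ by Proposition~\ref{prop:factor}(1). Let $\Qcal$ be the bundle that computes $\deg_\Ycal Q$.

Near any point $v\in B'_n$, a generator of $\ell$ is represented by a $q$-form $\beta$, the exterior product of local sections of $\mathcal E$ and of the $\ell_i$ with $i\notin I$. The pull-back of $\beta$ to $Y'_n$ is logarithmic at $v$. Its image in $\bigwedge^qQ_n$ is nonzero. This image does not depend on the representative, because $V$ maps to zero in $Q$.

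By Proposition~\ref{prop:log}, this image is a regular section of $(\det\Qcal)(G)$ near the fiber over $v$. Here we use that $\Qcal$ is a subbundle of a locally free quotient of the pull-back of $\Omega_\Ycal$. On a normal model of $Y'_n$ over $B'_n$, we thus obtain a nonzero map from the pull-back of $\ell$ to $(\det\Qcal)(G)$.

Intersect with the nef class $\Lcal_j^r$, divide by $h_n$ and by the degree of this model over $\Ycal_n$, and let $n$ and then $j$ tend to infinity. By \eqref{eq:Hodge},
\[
\deg_\Ycal Q+\lb G\cdot L^r\rb\geq(L^r).
\]
Hence $\deg_\Ycal Q\geq(L^r)/2>0$, which contradicts Proposition~\ref{prop:taut}.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that, for every $n$, the statement with $C=n$ fails for some $s_n\in\Lambda(K_n)$. Each $K_n$ can be written as an extension of $K_0$ of degree at most $\gamma$. By Lemma~\ref{lem:descent}, the inequality $\hH(s_n)\geq1/n$ holds for almost all $n$.

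Let $Z\subset X_s$ be the Zariski closure of the set in Proposition~\ref{prop:sparse}. It is a proper invariant closed subset defined over $F$. For almost all $n$, its specialization $Z_n$ is a proper $f_{s_n}$-invariant closed subset, and its degree does not depend on $n$. Since the statement fails, for almost all $n$ there is a marked point $x_n\notin Z_n$ with $\hhat(x_n)\leq h_n/n$, heights being normalized over $K_0$. The point $x=(x_n)$ is small and does not lie in $Z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LS}]
A point with dense orbit does not lie in $Z_s$. So $\hhat(\sigma)>\hH(s)/C$, and $\hH(s)\geq1/C$. We may assume $C\geq1$, and the inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
The set $Z_s$ has dimension at most one, and $f_s$ permutes its components. Its one-dimensional components are therefore periodic curves. It has at most $C$ isolated points, and these are permuted by $f_s$, so they are periodic of period at most $C$.
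\end{proof}

\end{document}
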